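\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{clm}[thm]{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}

\calclayout

\title{Hyperbolic Dehn Filling and the Multiplicity of Volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of hyperbolic 3-manifolds of volume $V$ is a locally bounded function of $V$, answering a question of Gromov. We deduce this from a bound, independent of $V$, on the number of long Dehn fillings of volume $V$ of any given cusped manifold. For one cusp, this replaces the subpolynomial estimate of Jeon and Oh by a constant. We further show that their conjectural bounds $6$, $4$ and $2$ hold for all but $O(\log\log T)$ of the volumes of fillings with coefficient at most $T$.
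\end{abstract}

\maketitle

\section{Introduction}\label{intro}

All hyperbolic 3-manifolds in this paper are orientable, complete and of finite volume. If $M$ has $k$ cusps, we write $M(\kappa)$ for its Dehn filling with coefficient $\kappa=(\kappa_1,\dots,\kappa_k)$. Each $\kappa_j$ is a coprime pair $(p_j,q_j)$, or $\infty$ if the cusp is left unfilled. We put $|\kappa_j|:=|p_j|+|q_j|$ and $|\infty|:=\infty$. Our starting point is the following classical theorem (see \cite{G} or \cite[Chapter E]{BeP}).

\begin{thm}[J{\o}rgensen--Thurston]\label{JT}
The filling $M(\kappa)$ is hyperbolic when $\min_j|\kappa_j|$ is large, and its volume tends to $\vol M$ as $\min_j|\kappa_j|\to\infty$. Conversely, every sequence of pairwise non-isometric hyperbolic 3-manifolds of bounded volume has a subsequence of the form $M(\kappa^n)$, with $M$ fixed and $\min_j|\kappa^n_j|\to\infty$.
\end{thm}

Since filling decreases volume, the number $N(V)$ of isometry classes of hyperbolic 3-manifolds of volume $V$ is finite. The set of volumes has accumulation points, however, and Gromov asked how $N$ behaves near them.

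\begin{qtn}[Gromov \cite{G}; see \cite{HM} and {\cite[Question 2]{J2}}]\label{QG}
Is $N(V)$ locally bounded?
\end{qtn}

The basic case concerns a single 1-cusped manifold $M$. Let $N_M(V)$ be the number of coprime pairs $\pm(p,q)$ for which $M(p,q)$ is hyperbolic of volume $V$.

\begin{qtn}[{\cite[Question 1.3]{JO}}]\label{Q1}
Is $N_M$ bounded?
\end{qtn}

By Neumann and Zagier \cite{NZ}, the decrease in volume is, to first order, the reciprocal of a quadratic form in $(p,q)$. The number of lattice points on a circle is unbounded, so this term alone cannot give a positive answer. Hodgson and Masai \cite{HM} used gaps between the values of such forms to find infinitely many $V$ with $N(V)=1$. To our knowledge, the best results on Question \ref{Q1} are the following.

\begin{thm}\label{known}
Let $M$ be a 1-cusped hyperbolic 3-manifold.
\begin{enumerate}
\item \textnormal{(Jeon \cite{J2})} If the cusp shape of $M$ is quadratic, then $N_M$ is bounded.
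\item \textnormal{(Jeon--Oh \cite[Theorem 1.13]{JO})} Otherwise, $N_M(\vol M(p,q))=O((|p|+|q|)^\varepsilon)$ for every $\varepsilon>0$.
\end{enumerate}
\end{thm}

\subsection{Boundedness}

We answer both questions affirmatively. The first main theorem allows any number of cusps and any cusp shapes.

\begin{thm}\label{main1}
Let $M$ be a cusped hyperbolic 3-manifold. There are constants $L$ and $c$, depending only on $M$, such that for every $V\in\mathbb{R}$ at most $c$ filling coefficients $\kappa$ satisfy
\[\min_j|\kappa_j|\geq L\quad\text{and}\quad\vol M(\kappa)=V.\]
\end{thm}

When there is one cusp, only finitely many coefficients are excluded, and we obtain

\begin{cor}\label{onecusp}
The function $N_M$ is bounded for every 1-cusped hyperbolic 3-manifold $M$.
\end{cor}

Combining Theorems \ref{JT} and \ref{main1} gives the second main theorem.

\begin{thm}\label{main2}
For every $V_0>0$, we have $\sup_{V\leq V_0}N(V)<\infty$.
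\end{thm}

\subsection{Symmetries and sporadic volumes}\label{symm}

Let $M$ have one cusp, of shape $c_1$. Its \textit{analytic holonomy set} $\mathcal{X}_{ana}$ is a germ of a curve $v=c_1u+c_3u^3+\cdots$ at the origin of $\mathbb{C}^2$ (see Section \ref{hol}). Let $\overline{\mathcal{X}}_{ana}$ be its complex conjugate. We define $G_M$ to be the group of all $\sigma\in\mathrm{GL}_2(\mathbb{Q})$ such that
\[\det\sigma=1,\ \ \sigma\mathcal{X}_{ana}=\mathcal{X}_{ana}\qquad\text{or}\qquad\det\sigma=-1,\ \ \sigma\overline{\mathcal{X}}_{ana}=\mathcal{X}_{ana}.\]
An element $\sigma$ acts on the column vector $(p,q)^T$ through $(\sigma^T)^{-1}$. Call $V$ \textit{sporadic} if $M$ has two fillings of volume $V$ whose coefficients lie in different $G_M$-orbits.

On the basis of a large computation, Jeon and Oh predicted that these symmetries account for all coincidences between volumes of long fillings \cite[Conjecture 1.7, Theorems 1.8 and 1.10]{JO}. The third main theorem shows that exceptions are very rare.

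\begin{thm}\label{main3}
Let $M$ be a 1-cusped hyperbolic 3-manifold with cusp shape $c_1$. As $T\to\infty$, only $O(\log\log T)$ of the volumes $\vol M(p,q)$ with $|p|+|q|\leq T$ are sporadic. If $V$ is not sporadic, then
\begin{equation}\label{642}
N_M(V)\leq m_M:=\begin{cases}
6&\text{if }c_1\in\mathbb{Q}(\sqrt{-3}),\\
4&\text{if }c_1\in\mathbb{Q}(\sqrt{-1}),\\
2&\text{otherwise.}
\end{cases}
\end{equation}
\end{thm}

By Corollary \ref{onecusp}, the total number of volumes in this range is of order $T^2$. The bounds \eqref{642} appear in \cite[Corollary 1.12]{JO}, for all $V$ near $\vol M$, conditionally on the conjecture just mentioned. They are attained by m208, m135 and m009 respectively \cite[Section 7]{JO}. We do not prove that there are only finitely many sporadic volumes, and the constants in our theorems are not effective.

\subsection{The key ideas}

The Dehn filling points with coefficients of size between $H$ and $H^a$ lie in a ball of radius $O(1/H)$ in the deformation space. On so small a ball, the determinant method of Bombieri and Pila \cite{BP} needs no subdivision, and the factor $H^\varepsilon$ disappears. We apply the method to a sequence of putative counterexamples all at once, by working over Robinson's asymptotic field \cite{LR}. The outcome is a formal arc along which the volume is constant and the filling coefficients are algebraic functions. The use of Noether normalization in the determinant estimate follows Binyamini and Kato \cite{BK}, who built on \cite{BN}.

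This argument tolerates an error in the volume that is a large negative power of $H$, which allows us to treat cusps filled at very different scales. Counting with such errors was studied by Habegger \cite{H} in the o-minimal setting.

It remains to exclude the arc. Jeon and Oh \cite{JO} used Ax's theorem to prove transcendence properties of the one-cusped volume function. We combine Ax's theorem with the positivity of the Neumann--Zagier symplectic form to show that the volume is nonconstant on every algebraic arc, for any number of cusps.

\subsection{Outline of the paper}

Section \ref{prel} collects what we need from Neumann--Zagier theory. Section \ref{trans} contains the two transcendence statements, and Section \ref{count} the counting argument. Theorems \ref{main1} and \ref{main2} are proved in Section \ref{pf12}, and Theorem \ref{main3} in Section \ref{pf3}.

\section{Preliminaries}\label{prel}

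\subsection{Holonomy variety and potential}\label{hol}

Let $M$ have $k$ cusps, each with an oriented meridian--longitude pair, and let $u_j,v_j$ be the logarithmic holonomies of the $j$-th pair. By \cite[\S\S4--5]{NZ}, $u=(u_1,\dots,u_k)$ is a coordinate on the deformation space near the complete structure $u=0$. Moreover, there is a holomorphic function $\Phi(u)$, even in each variable, with
\[\Phi(0)=0,\qquad v_j=\frac12\frac{\partial\Phi}{\partial u_j}.\]
On a small closed polydisc $B\subset\mathbb{C}^k$ centered at $0$, the following hold.
\begin{enumerate}[(P1)]
\item $v_j=u_j\tau_j(u)$, where $\tau_j$ is holomorphic and $\im\tau_j>0$.
\item The symmetric matrix $\Omega:=(\partial v_j/\partial u_l)$ has positive definite imaginary part.
\item Each $e^{v_j}$ is algebraic over $\mathbb{C}(e^{u_1},\dots,e^{u_k})$.
\end{enumerate}
Indeed, $\Omega(0)$ is diagonal, and its entries $\tau_j(0)$ are the cusp shapes. Property (P3) holds because the points $(e^{u_j},e^{v_j})_j$ lie on a $k$-dimensional algebraic variety, the geometric component of the \textit{holonomy variety}. For $k=1$, $\mathcal{X}_{ana}$ is the germ of the graph of $v$.

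We call any $\Phi$ that is holomorphic near a closed polydisc $B$ centered at $0$, vanishes at $0$, and satisfies (P1)--(P3) a \textit{potential}. The sum of two potentials in disjoint sets of variables is a potential. So is the restriction of a potential to $u_l=0$. To check (P3) for the restriction, remove all factors $e^{u_l}-1$ from a polynomial relation before setting $u_l=0$.

\subsection{Neumann--Zagier volume formula}\label{NZvf}

Fix a potential. Write
\[w_j:=(u_j,v_j)=x_j+iy_j\qquad(x_j,y_j\in\mathbb{R}^2),\]
and let $w=x+iy$ be the vector $(w_1,\dots,w_k)$. For two vectors in a plane, $\omega$ denotes their determinant. For $k$-tuples of such vectors, $\omega(\xi,\eta):=\sum_j\omega(\xi_j,\eta_j)$. Since $\Omega$ is symmetric, for real $\xi,\eta$ we have
\begin{equation}\label{pos}
\xi+i\eta=\big(\zeta_j,(\Omega\zeta)_j\big)_j\quad\Longrightarrow\quad\omega(\xi,\eta)=\overline{\zeta}^{\,T}(\im\Omega)\,\zeta.
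\end{equation}
Define real analytic functions on $B$ by
\[\ell_j:=\frac{\omega(x_j,y_j)}{2\pi}=\frac{|u_j|^2\im\tau_j}{2\pi},\qquad
\Theta:=\frac14\im\Big(\Phi-\sum_ju_jv_j\Big)-\frac{\pi}{2}\sum_j\ell_j.\]
From $d(\Phi-\sum u_jv_j)=-\omega(w,dw)$ we get
\begin{equation}\label{dTheta}
d\Theta=-\tfrac12\,\omega(x,dy).
\end{equation}

We use the maximum norm on $\mathbb{C}^k$. Call $\kappa\in(\mathbb{R}^2\cup\{\infty\})^k$ \textit{long} if every $|\kappa_j|\geq L$, and \textit{integral} if its finite entries lie in $\mathbb{Z}^2$. Let $\Psi_\kappa(u)$ have $j$-th coordinate $2\pi i/(p_j+q_j\tau_j(u))$, or $0$ if $\kappa_j=\infty$. By (P1), $|p_j+q_j\tau_j|\asymp|\kappa_j|$ uniformly on $B$. So we may fix $L$ such that, for long $\kappa$, the map $\Psi_\kappa$ is $\frac12$-Lipschitz and sends $B$ into its interior. Its unique fixed point $u(\kappa)$ is the \textit{Dehn filling point} of $\kappa$. We abbreviate $\Theta(u(\kappa))$ to $\Theta(\kappa)$.

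For the potential of $M$, with $L$ large enough, the \textit{Neumann--Zagier volume formula} \cite[\S5]{NZ} states that every long filling satisfies
\begin{equation}\label{NZ}
\vol M(\kappa)=\vol M+\Theta(\kappa).
\end{equation}

For $\kappa_j\neq\infty$ put $\mu_j:=(q_j,-p_j)$. The filling equation $p_ju_j+q_jv_j=2\pi i$ reads $\omega(\mu_j,w_j)=2\pi i$. Hence, at $u(\kappa)$,
\begin{equation}\label{fill}
x_j=\ell_j\mu_j,\qquad\omega(\mu_j,y_j)=2\pi.
\end{equation}
Also $\ell_j\asymp|\kappa_j|^{-2}$ at this point.

\begin{lem}\label{unfill}
There is $C\geq1$ with the following property. Let $\kappa$ be long, let $I\subset\{1,\dots,k\}$ be nonempty, and put $h:=\min_{j\in I}|\kappa_j|$. If $\kappa^I$ is obtained by replacing the entries indexed by $I$ with $\infty$, then
\[|u(\kappa)-u(\kappa^I)|\leq Ch^{-1},\qquad C^{-1}h^{-2}\leq\Theta(\kappa^I)-\Theta(\kappa)\leq Ch^{-2}.\]
\end{lem}

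\begin{proof}
The $\frac12$-Lipschitz maps $\Psi_\kappa$ and $\Psi_{\kappa^I}$ differ by $O(h^{-1})$, and therefore so do their fixed points.

Next, replace one finite entry $\kappa_j$ by $\kappa_j/s$ and keep the others fixed. The filling point is a smooth function of $s\in[0,1]$. For $l\neq j$ we have $\omega(x_l,dy_l/ds)=0$, either by \eqref{fill} or because $x_l=0$. For the $j$-th cusp, \eqref{fill} gives $\omega(x_j,dy_j/ds)=2\pi\ell_j/s$. By \eqref{dTheta},
\[-\frac{d\Theta}{ds}=\frac{\pi\ell_j}{s}\asymp s|\kappa_j|^{-2}.\]
Integrating, for each $j\in I$ in turn, gives $\Theta(\kappa^I)-\Theta(\kappa)\asymp\sum_{j\in I}|\kappa_j|^{-2}$.
\end{proof}

\subsection{The symmetry group}

The next lemma is essentially contained in \cite{J2,JO}. We include its short proof.

\begin{lem}\label{group}
If $M$ has one cusp, then $v(u)$ is not linear, $-\mathrm{Id}\in G_M$, and $|G_M|\leq2m_M$.
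\end{lem}

\begin{proof}
As $c_1\notin\mathbb{Q}$, the functions $e^{(m+nc_1)u}$ with $m,n\in\mathbb{Z}$ are linearly independent. So $v=c_1u$ would violate (P3). Since $v$ is odd, $-\mathrm{Id}\in G_M$.

In the coordinates $(s_1,s_2)$ given by the basis $(1,c_1),(1,\overline{c}_1)$, the germ $\mathcal{X}_{ana}$ has the form $s_2=bs_1^r+\cdots$ with $b\neq0$ and $r\geq2$. An element $\sigma\in G_M$ of determinant $1$ is real and preserves the tangent line. It therefore acts as $\mathrm{diag}(\lambda,\overline{\lambda})$, where $|\lambda|=1$ and $\lambda\in\mathbb{Q}+\mathbb{Q}c_1$. Invariance of the germ gives $\overline{\lambda}=\lambda^r$. Thus $\lambda$ is a root of unity of degree at most $2$, and $\mathbb{Q}(\lambda)=\mathbb{Q}(c_1)$ unless $\lambda=\pm1$. So there are at most $m_M$ such $\sigma$, and they form a subgroup of index at most $2$.
\end{proof}

\section{Algebraic Arcs and Transcendentality}\label{trans}

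\subsection{Algebraic arcs}

Fix a potential. Let $\mathcal{A}$ be the ring of real analytic functions defined near $B$, and let $z_1,\dots,z_{2k}\in\mathcal{A}$ be the real and imaginary parts of the $u_j$. Let $R$ be an ordered field containing $\mathbb{R}$.

\begin{dfn}\label{arc}
An \textit{algebraic arc} over $R$ is an $\mathbb{R}$-algebra homomorphism $\gamma:\mathcal{A}\to R[[t]]$ such that:
\begin{enumerate}[(A1)]
\item $\frac{d}{dt}\gamma(f)=\sum_l\gamma(\partial f/\partial z_l)\frac{d}{dt}\gamma(z_l)$ for all $f$, and some $\gamma(z_l)$ is nonconstant;
\item if $f>0$ on $B$, then $\gamma(f)$ has positive constant term;
\item for each $j$, $\gamma(\ell_j)\neq0$ and both entries of $\mu_j:=\gamma(x_j)/\gamma(\ell_j)$ are algebraic over $R(t)$.
\end{enumerate}
\end{dfn}

For $R=\mathbb{R}$, an example is Taylor expansion along a real algebraic curve of long coefficients. We extend $\gamma$ complex linearly, and we omit it from formulas that are understood to hold along the arc. A dot denotes $d/dt$. Note that \eqref{fill} holds along the arc, by the definitions of $\ell_j$ and $\mu_j$. We say that the arc has \textit{moving slopes} if $\omega(\mu_j,\dot\mu_j)\neq0$ for every $j$.

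This section proves the following two propositions.

\begin{prop}\label{transc1}
The function $\Theta$ is nonconstant along every algebraic arc.
\end{prop}

\begin{prop}\label{transc2}
Let $\Phi$ be a potential in one variable, with volume function $\Theta$. Consider an algebraic arc with moving slopes for the potential $\Phi(u_1)+\Phi(u_2)$, and suppose $\Theta(u_1)-\Theta(u_2)$ is constant along it. Then there is $\sigma\in\mathrm{GL}_2(\mathbb{Q})$ with $\epsilon:=\det\sigma=\pm1$ such that, along the arc,
\[x_2=\sigma x_1,\qquad\dot y_2=\epsilon\sigma\dot y_1.\]
\end{prop}

\subsection{A consequence of Ax's theorem}

The transcendence input is the following.

\begin{thm}[{\cite[Theorem 3]{A}}]\label{Ax}
Let $\mathbb{K}$ be a field of characteristic zero with a derivation whose field of constants is $K$. Let $r\geq1$, and let $a_1,\dots,a_r\in\mathbb{K}$ and $b_1,\dots,b_r\in\mathbb{K}^\times$ satisfy $\dot b_l=\dot a_lb_l$. If the $\dot a_l$ are $\mathbb{Q}$-linearly independent, then $K(a_1,\dots,a_r,b_1,\dots,b_r)$ has transcendence degree at least $r+1$ over $K$.
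\end{thm}

Fix an algebraic arc, and put $K:=R(i)$ and $\mathbb{K}:=K((t))$. Conjugation acts on $\mathbb{K}$ with fixed field $R((t))$. We call the elements of $R((t))$ \textit{real}, and order them by the sign of the lowest coefficient. By (A2), applied to principal minors, $\im\Omega$ is positive definite over $R((t))$.

Consider the following subspaces of $\mathbb{K}^{2k}=(\mathbb{K}^2)^k$:
\[\Lambda:=\mathbb{K}\mu_1\times\dots\times\mathbb{K}\mu_k,\qquad\mathcal{T}:=\big\{(\zeta_j,(\Omega\zeta)_j)_j:\zeta\in\mathbb{K}^k\big\}.\]
As $\im\Omega$ is invertible, $\mathbb{K}^{2k}=\mathcal{T}\oplus\overline{\mathcal{T}}$. Let $J$ act by $-i$ on $\mathcal{T}$ and by $i$ on $\overline{\mathcal{T}}$. Then $J$ is a real operator, $J^2=-1$, and its graph is
\[\Gamma:=\{(\xi,J\xi)\}=\{(\xi,\eta):\xi+i\eta\in\mathcal{T},\ \xi-i\eta\in\overline{\mathcal{T}}\}.\]
By \eqref{pos} and (A1),
\begin{equation}\label{posJ}
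\omega(\xi,J\xi)>0\ \text{ for real }\xi\neq0,\qquad\dot y=J\dot x\neq0.
\end{equation}
Write $\Lambda^2:=\Lambda\times\Lambda$. Since $\omega$ vanishes on $\Lambda$, the space $\Lambda^2\cap\Gamma$ contains no nonzero real vector. It is stable under conjugation, so
\begin{equation}\label{transverse}
\Lambda^2\cap\Gamma=0.
\end{equation}

Let $\mathcal{D}$ be the $\mathbb{K}$-vector space of all derivations of the abstract field $\mathbb{K}$ that vanish on $K(t)$. No continuity is required. By (A3), every $\partial\in\mathcal{D}$ kills $\mu_j$ and $\dot\mu_j$. Below, exponentials and quotients of vectors are taken entrywise.

\begin{lem}\label{tangent}
For $\partial\in\mathcal{D}$ we have $\partial e^w/e^w\in\mathcal{T}$ and $\partial e^{\overline w}/e^{\overline w}\in\overline{\mathcal{T}}$.
\end{lem}

\begin{proof}
Some care is needed, because the arc may lie in the singular locus of the holonomy variety. Fix $j$, and let $P$ be a nonzero complex polynomial with $P(e^{u_1},\dots,e^{u_k},e^{v_j})=0$ on $B$. Let $b\in\mathbb{K}^{k+1}$ be this tuple of exponentials along the arc. Let $P_r(X)$ be the lowest nonzero homogeneous part of $P(b+X)$, of degree $r\geq1$.

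Expand the identity $P=0$ at $u+\zeta$ in powers of $\zeta$, and apply $\gamma$ to the coefficients. The terms of degree $r$ show that $P_r$ vanishes on the hyperplane
\[\Pi:=\big\{(b_1\zeta_1,\dots,b_k\zeta_k,b_{k+1}(\Omega\zeta)_j):\zeta\in\mathbb{K}^k\big\}.\]
All partial derivatives of $P$ of order $r-1$ vanish at $b$. Applying $\partial$ to these equations shows that the derivative of $P_r$ in the direction $\partial b$ is identically zero. Hence $P_r$ vanishes on $\Pi+\mathbb{K}\,\partial b$, which forces $\partial b\in\Pi$. As $j$ is arbitrary, the first assertion follows. For the second, apply the first to the derivation $f\mapsto\overline{\partial\overline f}$.
\end{proof}

Let $W_x$ and $W_y$ be the smallest subspaces of $\mathbb{K}^{2k}$ defined over $\mathbb{Q}$ that contain $\dot x$ and $\dot y$ respectively. Put $W:=W_x\times W_y$.

\begin{lem}\label{split}
The following hold.
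\begin{enumerate}
\item $W=(W\cap\Lambda^2)\oplus(W\cap\Gamma)$.
\item $\{(\partial x,\partial y):\partial\in\mathcal{D}\}=W\cap\Lambda^2=(W_x\cap\Lambda)\times(W_y\cap\Lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
The entries of $\dot x$ are real and those of $i\dot y$ are purely imaginary. Together they therefore span a $\mathbb{Q}$-vector space of dimension $\dim W_x+\dim W_y=\dim W$. By Theorem \ref{Ax}, the field $K(t)(x,y,e^x,e^{iy})$ has transcendence degree at least $\dim W$ over $K(t)$. In characteristic zero, a derivation can be prescribed freely on a transcendence basis. So the linear map
\[\partial\longmapsto\left((\partial x,\partial y),\ \Big(\frac{\partial e^x}{e^x},\frac{\partial e^{iy}}{ie^{iy}}\Big)\right)\]
on $\mathcal{D}$ has rank at least $\dim W$.

If an integer combination of the entries of $x$, or of $iy$, is constant, then so is its exponential, and $\partial$ kills both. Thus both displayed pairs lie in $W$. The first lies in $\Lambda^2$ by \eqref{fill}, and the second lies in $\Gamma$ by Lemma \ref{tangent}. So the image is contained in $(W\cap\Lambda^2)\times(W\cap\Gamma)$. By \eqref{transverse}, this product has dimension at most $\dim W$. Its dimension is therefore exactly $\dim W$, and the map is onto it. This gives both assertions.
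\end{proof}

\subsection{Proofs of the propositions}

Differentiating \eqref{fill}, we may define
\[g_j:=\omega(\mu_j,\dot y_j)=-\omega(\dot\mu_j,y_j).\]
Then $\omega(x_j,\dot y_j)=\ell_jg_j$, and for $\partial\in\mathcal{D}$,
\begin{equation}\label{rules}
\partial x_j=(\partial\ell_j)\mu_j,\qquad\partial g_j=-\omega(\dot\mu_j,\partial y_j).
\end{equation}

\begin{proof}[Proof of Proposition \ref{transc1}]
Suppose $\Theta$ is constant, so that $\sum_j\ell_jg_j=0$ by \eqref{dTheta}. By Lemma \ref{split}(1), we can write
\[(0,\dot y)=(-\xi,\lambda)+(\xi,J\xi),\qquad\xi\in W_x\cap\Lambda,\quad\lambda\in W_y\cap\Lambda.\]
The decomposition is unique, so $\xi$ and $\lambda$ are real. By Lemma \ref{split}(2), there is $\partial\in\mathcal{D}$ with $\partial x=\xi$ and $\partial y=0$. Using \eqref{rules} and $\omega(\xi,\lambda)=0$, we find
\[0=\partial\sum_j\ell_jg_j=\sum_j(\partial\ell_j)\,\omega(\mu_j,\dot y_j)=\omega(\xi,\dot y)=\omega(\xi,J\xi).\]
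Hence $\xi=0$. It follows that $\dot y=\lambda\in W_y\cap\Lambda$, and so every $g_j$ is zero.

Lemma \ref{split}(2) now provides $\partial'\in\mathcal{D}$ with $\partial'y=\dot y$. Applying it to $g_j=0$ gives $\omega(\dot\mu_j,\dot y_j)=0$. Therefore
\[\omega(\dot x,\dot y)=\sum_j\big(\dot\ell_jg_j+\ell_j\,\omega(\dot\mu_j,\dot y_j)\big)=0,\]
which contradicts \eqref{posJ}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transc2}]
For $j=1,2$, restricting $\gamma$ to functions of $u_j$ gives an algebraic arc for $\Phi$. We mark the objects attached to it with a superscript $j$. The spaces $W_x^j,W_y^j$ are nonzero and defined over $\mathbb{Q}$. Since the slope moves, neither is contained in the line $\mathbb{K}\mu_j$. Lemma \ref{split}(1) then gives $\dim(W^j\cap\Gamma^j)=2$, so $\Gamma^j\subset W^j$ and $W_x^j=W_y^j=\mathbb{K}^2$.

This has two consequences for the original arc. First, $W_x$ and $W_y$ project onto each factor $\mathbb{K}^2$. Second, by Lemma \ref{split}(2) for a restricted arc, there are derivations with $\partial x\neq0$ and derivations with $\partial y\neq0$. Thus $W_x\cap\Lambda$ and $W_y\cap\Lambda$ are nonzero.

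By the hypothesis and Proposition \ref{transc1},
\begin{equation}\label{equal}
\ell_1g_1=\ell_2g_2\neq0.
\end{equation}
Take $\xi=(\alpha_1\mu_1,\alpha_2\mu_2)\in W_x\cap\Lambda$ and $\eta=(\beta_1\mu_1,\beta_2\mu_2)\in W_y\cap\Lambda$. Apply to \eqref{equal} derivations with $(\partial x,\partial y)=(\xi,0)$ and $(0,\eta)$. By \eqref{rules},
\[\alpha_1g_1=\alpha_2g_2,\qquad\beta_1\ell_1\,\omega(\mu_1,\dot\mu_1)=\beta_2\ell_2\,\omega(\mu_2,\dot\mu_2).\]
So $W_x\cap\Lambda=\mathbb{K}x$, and $W_y\cap\Lambda$ is a line spanned by a vector with $\beta_1\beta_2\neq0$.

Decomposing the vectors of $0\times W_y$ by Lemma \ref{split}(1) shows that
\[W_y\subset(W_y\cap\Lambda)+J(W_x\cap\Lambda),\]
and the same holds with $x$ and $y$ exchanged. Hence $W_x$ and $W_y$ have dimension at most $2$. As they project onto both factors, they are the graphs of matrices $\sigma$ and $\sigma'$ in $\mathrm{GL}_2(\mathbb{Q})$. In particular $x_2=\sigma x_1$ and $\dot y_2=\sigma'\dot y_1$.

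Both $\sigma\mu_1$ and $\sigma'\mu_1$ are proportional to $\mu_2$, so $\mu_1$ is an eigenvector of $\sigma^{-1}\sigma'$. Eigenvectors of a nonscalar constant matrix have constant slope. Thus $\sigma'=\epsilon\sigma$ with $\epsilon\in\mathbb{Q}$. Lemma \ref{split}(1) gives $\dim(W\cap\Gamma)=2$, that is, $JW_x=W_y$. Writing $J=J_1\oplus J_2$, this says $J_2=\epsilon\sigma J_1\sigma^{-1}$, and squaring yields $\epsilon^2=1$. Finally,
\[\ell_2g_2=\omega(x_2,\dot y_2)=\epsilon(\det\sigma)\,\ell_1g_1,\]
so $\det\sigma=\epsilon$ by \eqref{equal}.
\end{proof}

\section{Counting Dehn Filling Points}\label{count}

Here we show that unboundedly many Dehn filling points in small balls give rise to an algebraic arc.

\subsection{Robinson's field and Tate algebras}

Fix real numbers $H_n\geq2$ tending to infinity, and a nonprincipal ultrafilter on $\mathbb{N}$. ``Almost all $n$'' refers to this ultrafilter. For a real sequence $(a_n)$, let $\|(a_n)\|$ be the limit of $|a_n|^{1/\log_2H_n}$ along the ultrafilter. A sequence of norm zero is called \textit{negligible}. \textit{Robinson's field} $R$ is the ring of sequences of finite norm modulo the negligible ones \cite{LR}. We write $[a_n]$ for the class of $(a_n)$.

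The field $R$ contains $\mathbb{R}$ and is ordered by the sign of $a_n$ for almost all $n$. The function $\|\cdot\|$ is a non-archimedean absolute value on it, with $\|[H_n]\|=2$. Bounded sequences have norm at most $1$. The field is complete: elements $a^{(r)}$ with $\|a^{(r)}\|<2^{-r}$ have representatives with $|a_n^{(r)}|\leq H_n^{-r}$ for all $n$, and these can be summed termwise. The classes of integer sequences form a subring $\mathbf{Z}$, and
\begin{equation}\label{gap}
\|a\|\geq1\quad\text{for all nonzero }a\in\mathbf{Z}.
\end{equation}
An integer sequence is negligible only if it vanishes for almost all $n$.

The \textit{Tate algebra} $\mathbb{T}=R\langle Z_1,\dots,Z_d\rangle$ consists of the power series whose coefficients tend to zero. We use the following standard facts.

\begin{thm}[{\cite[\S\S5.2.6, 6.1.2, 7.1.1]{BGR}}]\label{tate}
The ring $\mathbb{T}$ is Noetherian and factorial, and its maximal ideals have height $d$. Its completion at a point $Z^0\in R^d$ of the closed unit polydisc is $R[[Z-Z^0]]$. For every prime ideal $\mathfrak{p}$, there are $m\geq0$ and $Y_1,\dots,Y_m\in\mathbb{T}$, with coefficients of norm at most $1$, that induce a finite injective homomorphism $R\langle Y_1,\dots,Y_m\rangle\to\mathbb{T}/\mathfrak{p}$.
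\end{thm}

After a translation, we may assume that the $Y_l$ have no constant terms. By the going-down theorem, every maximal ideal of $\mathbb{T}/\mathfrak{p}$ has height $m$.

\subsection{From many points to an arc}

Fix a potential and $a\geq1$. Suppose that for every sufficiently large $n$ we are given $H_n\geq n$, a point $b_n\in B$, and distinct long coefficients $\kappa^{n,1},\dots,\kappa^{n,n}\in(\mathbb{Z}^2)^k$ such that
\begin{equation}\label{data}
|\kappa_j^{n,s}|\leq H_n^a,\qquad|u(\kappa^{n,s})-b_n|\leq2/H_n.
\end{equation}
Let $R$ be Robinson's field for $(H_n)$. For $f\in\mathcal{A}$ and $s\geq1$, let $f[s]\in R$ be the class of the sequence $f(u(\kappa^{n,s}))$, which is defined for all large $n$.

\begin{prop}\label{makearc}
There are an algebraic arc $\gamma$ over $R$ and an index $s_0$ with the following properties.
\begin{enumerate}
\item For every $f\in\mathcal{A}$, the constant term of $\gamma(f)$ is $f[s_0]$.
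\item If $f[s]$ does not depend on $s$, then $\gamma(f)$ is constant.
\item If $\kappa_j^{n,1},\dots,\kappa_j^{n,n}$ are pairwise non-proportional for each $n$ and $j$, then $\gamma$ has moving slopes.
\end{enumerate}
\end{prop}

\begin{proof}
Put $d:=2k$ and identify $\mathbb{C}^k$ with $\mathbb{R}^d$. For $f\in\mathcal{A}$ and $s\geq1$ define
\[\hat f:=\sum_\alpha\left[H_n^{-|\alpha|/2}\,\frac{f^{(\alpha)}(b_n)}{\alpha!}\right]Z^\alpha,\qquad Z^s:=\big[H_n^{1/2}(u(\kappa^{n,s})-b_n)\big]\in R^d.\]
Let $\theta:=2^{-1/2}$. Each derivative of $f$ is bounded on $B$, so the coefficient of $Z^\alpha$ has norm at most $\theta^{|\alpha|}$. Thus $f\mapsto\hat f$ is a homomorphism $\mathcal{A}\to\mathbb{T}$, and it satisfies
\begin{equation}\label{chain}
d\hat f=\sum_l\widehat{\partial f/\partial z_l}\;d\hat z_l.
\end{equation}
The coordinates of $Z^s$ have norm at most $\theta$. The Taylor polynomial of $f$ at $b_n$ of degree $r$ approximates $f(u(\kappa^{n,s}))$ with error $O_{f,r}(H_n^{-r-1})$. Letting $r\to\infty$, we get
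\begin{equation}\label{taylor}
\hat f(Z^s)=f[s].
\end{equation}

Let $\phi=(\phi_1,\dots,\phi_d)$ list the entries of $\hat x_1/\hat\ell_1,\dots,\hat x_k/\hat\ell_k$. Write $\phi_l=f_l/f_0$, where $f_0:=\prod_j\hat\ell_j$ and $f_l\in\mathbb{T}$. By \eqref{fill}, \eqref{data} and $\ell_j\asymp|\kappa_j|^{-2}$,
\begin{equation}\label{values}
\|f_0(Z^s)\|\geq2^{-2ak},\qquad\phi(Z^s)=\big([q_j^{n,s}],-[p_j^{n,s}]\big)_j\in\mathbf{Z}^d.
\end{equation}
In particular, the points $Z^s$ are distinct.

The Jacobian of $\phi$ is invertible at each $Z^s$. To see this, consider a tangent vector in $R^d$ killed by $d\phi$, and write $\delta$ for differentiation in its direction. The identities \eqref{fill} give $\delta x_j=(\delta\ell_j)\mu_j$ and $\omega(\mu_j,\delta y_j)=0$. So $\omega(\delta x,\delta y)=0$, and \eqref{pos} forces $\delta u=0$. The tangent vector is therefore zero.

Since $\mathbb{T}$ is Noetherian, among the infinite subsets of $\{Z^1,Z^2,\dots\}$ there is one, $S$, whose vanishing ideal $\mathfrak{p}\subset\mathbb{T}$ is as large as possible. Any element vanishing at infinitely many points of $S$ then lies in $\mathfrak{p}$, so $\mathfrak{p}$ is prime. Take $Y_1,\dots,Y_m$ as in Theorem \ref{tate}, without constant terms. Then $\|Y_l\|\leq\theta$ at each point of $S$. Also $m\geq1$, because $S$ is infinite.

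\begin{clm}\label{dim}
The Zariski closure of $\phi(S)$ in affine $d$-space over $R$ has dimension at most $m$.
\end{clm}

\begin{proof}[Proof of Claim \ref{dim}]
Otherwise some $m+1$ of the $\phi_l$ satisfy no polynomial relation on $S$. Let $D$ be a large integer. The $\rho:=\binom{D+m+1}{m+1}$ monomials $\phi^\alpha$ of degree at most $D$ in these functions are linearly independent on $S$. So there are $P_1,\dots,P_\rho\in S$ with
\[\Delta:=\det\big(\phi^\alpha(P_\nu)\big)_{\alpha,\nu}\neq0.\]
By \eqref{gap} and \eqref{values}, $\|\Delta\|\geq1$.

Let $e_1=1,e_2,\dots,e_r\in\mathbb{T}$ generate $\mathbb{T}/\mathfrak{p}$ as a module over $R\langle Y\rangle$. Represent multiplication by $f_0,\dots,f_d$ on these generators by matrices over $R\langle Y\rangle$. Let $A\geq1$ bound the norms of all coefficients of the matrix entries and of the $e_l$. Each $f_0^D\phi^\alpha$ is a product of $D$ of the elements $f_0,\dots,f_d$. By the ultrametric inequality,
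\[f_0^D\phi^\alpha\equiv\sum_{l,\beta}c_{\alpha,l,\beta}\,Y^\beta e_l\pmod{\mathfrak{p}},\qquad\|c_{\alpha,l,\beta}\|\leq A^D.\]

Evaluate at the $P_\nu$, and expand $\det\big((f_0^D\phi^\alpha)(P_\nu)\big)$ multilinearly in its rows. Each term corresponds to a choice of one pair $(l,\beta)$ for each $\alpha$, and it vanishes unless these $\rho$ pairs are distinct. Put $E:=\lfloor(\rho/(2r))^{1/m}\rfloor$. At most $rE^m\leq\rho/2$ pairs have $|\beta|<E$. Hence every term has norm at most $A^{(D+1)\rho}\theta^{E\rho/2}$. Together with \eqref{values}, this gives
\[1\leq\|\Delta\|^{1/\rho}\leq2^{2akD}A^{D+1}\theta^{E/2}.\]
Since $E$ grows like $D^{1+1/m}$, this fails for large $D$.
\end{proof}

Let $\mathfrak{q}\subset R[X_1,\dots,X_d]$ be the ideal of $\phi(S)$. It is the kernel of the map $X\mapsto\phi$ to the fraction field of $\mathbb{T}/\mathfrak{p}$, so it is prime. Its variety has dimension $m'\leq m$. Since $\phi(S)$ is dense in this variety and the characteristic is zero, there is $Z^{s_0}\in S$ such that $X^0:=\phi(Z^{s_0})$ is a smooth point. After reordering the coordinates,
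\[R[[X-X^0]]/(\mathfrak{q})=R[[t_1,\dots,t_{m'}]],\qquad t_l=X_l-X_l^0.\]
Moreover, some $d-m'$ elements of $\mathfrak{q}$ have invertible Jacobian at $X^0$ with respect to the remaining coordinates.

As the Jacobian of $\phi$ is invertible, $X\mapsto\phi$ identifies $R[[X-X^0]]$ with $R[[Z-Z^{s_0}]]$, and it sends $\mathfrak{q}$ into $(\mathfrak{p})$. We obtain a surjection
\[R[[t_1,\dots,t_{m'}]]\longrightarrow R[[Z-Z^{s_0}]]/(\mathfrak{p}).\]
The source is a domain of dimension $m'\leq m$. The target is a completed local ring of $\mathbb{T}/\mathfrak{p}$, and so has dimension $m$. Hence $m'=m$ and the map is an isomorphism. By Krull's intersection theorem, $\mathbb{T}/\mathfrak{p}$ embeds in $R[[t_1,\dots,t_m]]$.

For a nonzero $\lambda\in R^m$, define $\gamma$ as the composite
\[\mathcal{A}\longrightarrow\mathbb{T}/\mathfrak{p}\longrightarrow R[[t_1,\dots,t_m]]\xrightarrow{\ t_l\mapsto\lambda_lt\ }R[[t]].\]
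Thus $\gamma(f)=\hat f(Z(t))$ for a nonconstant $Z(t)\in R[[t]]^d$ with $Z(0)=Z^{s_0}$. Now \eqref{chain} gives (A1), and \eqref{taylor} gives (1) and hence (A2). The first $m$ entries of $\phi(Z(t))$ are $X_l^0+\lambda_lt$. The other $d-m$ solve $d-m$ polynomial equations over $R(t)$ with nonzero Jacobian, so they are algebraic over $R(t)$. Together with \eqref{values}, this gives (A3). If $f[s]=c$ for all $s$, then $\hat f-c\in\mathfrak{p}$, which proves (2).

Under the hypothesis of (3), the element $\prod_j\omega(\hat x_j,x_j[s_0])$ is nonzero at every $Z^s$ with $s\neq s_0$. Its image in $R[[t_1,\dots,t_m]]$ is therefore nonzero. Choose $\lambda$ outside the zero set of the lowest homogeneous part of this image. Then no $\mu_j(t)$ is proportional to $\mu_j(0)$, so the slopes move.
\end{proof}

\begin{cor}\label{onescale}
For every potential and every $a\geq1$, there is an integer $n=n(a)\geq2$ with the following property. For all $H\geq n$, $b\in B$ and $c\in\mathbb{R}$, fewer than $n$ long integral coefficients $\kappa$ satisfy
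\[|\kappa_j|\leq H^a\ \text{ whenever }\kappa_j\neq\infty,\qquad|u(\kappa)-b|\leq2/H,\qquad|\Theta(\kappa)-c|\leq H^{-n}.\]
\end{cor}

\begin{proof}
First count only the coefficients with no entry $\infty$. If every $n$ fails, we obtain data as in \eqref{data} with $|\Theta(\kappa^{n,s})-\Theta(\kappa^{n,1})|\leq2H_n^{-n}$. Then $\Theta[s]$ does not depend on $s$. By Proposition \ref{makearc}, $\Theta$ is constant along an algebraic arc, contrary to Proposition \ref{transc1}.

For coefficients whose infinite entries occupy a given proper subset of the positions, apply this case to the restriction of $\Phi$ to the corresponding coordinate subspace, and to the projection of $b$. Add the integers obtained for all these subsets, and add $1$ for the coefficient $(\infty,\dots,\infty)$. The sum has the required property.
\end{proof}

\section{Proofs of Theorems \ref{main1} and \ref{main2}}\label{pf12}

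\subsection{Proof of Theorem \ref{main1}}

By \eqref{NZ}, it is enough to prove the following claim and take $I=\{1,\dots,k\}$.

\begin{clm}\label{induct}
There is $C_1\geq1$, depending only on $M$, with the following property. Let $I\subset\{1,\dots,k\}$, and let $\mathcal{S}$ be a set of long integral coefficients that agree outside $I$ and have the same value $c$ of $\Theta$. Then $|\mathcal{S}|\leq C_1^{|I|}$.
\end{clm}

\begin{proof}
With $C$ from Lemma \ref{unfill} and $n(\cdot)$ from Corollary \ref{onescale}, define
\[a_0:=2,\qquad a_{r+1}:=a_r+n(a_r),\qquad H_0:=\max\{C^3,n(a_0),\dots,n(a_k)\}.\]
We use induction on $|I|$, the case $I=\emptyset$ being trivial.

The coefficient $\kappa^0:=\kappa^I$ is the same for all $\kappa\in\mathcal{S}$. If $\Theta(\kappa^0)\leq c$, then $\mathcal{S}\subset\{\kappa^0\}$ by Lemma \ref{unfill}. Otherwise put $H:=C^{-2}(\Theta(\kappa^0)-c)^{-1/2}$. By the same lemma, every $\kappa\in\mathcal{S}$ satisfies
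\[CH\leq\min_{j\in I}|\kappa_j|\leq C^3H,\qquad|u(\kappa)-u(\kappa^0)|\leq1/H.\]
Consider the set
\[\mathcal{P}:=\{(j,\kappa_j):\kappa\in\mathcal{S},\ j\in I,\ |\kappa_j|\leq C^3H\}.\]
Every member of $\mathcal{S}$ contributes an element to $\mathcal{P}$. By induction, each element comes from at most $C_1^{|I|-1}$ members. So it suffices to bound $|\mathcal{P}|$ in terms of $M$ alone, and to let $C_1$ be this bound.

Such a bound is clear if $H<H_0$, so let $H\geq H_0$ and $\kappa\in\mathcal{S}$. One of the $k+1$ disjoint intervals $(H^{a_r},H^{a_{r+1}}]$, $0\leq r\leq k$, contains none of the numbers $|\kappa_j|$. For this $r$, form $\kappa'$ by replacing every entry of $\kappa$ of size greater than $H^{a_r}$ with $\infty$. The replaced entries have size greater than $H^{a_{r+1}}$, so Lemma \ref{unfill} gives
\begin{align*}
|u(\kappa')-u(\kappa^0)|&\leq1/H+CH^{-a_{r+1}}\leq2/H,\\
|\Theta(\kappa')-c|&\leq CH^{-2a_{r+1}}\leq H^{-n(a_r)}.
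\end{align*}
By Corollary \ref{onescale}, there are fewer than $\sum_{r=0}^kn(a_r)$ possibilities for $\kappa'$. Since $C^3H\leq H^2\leq H^{a_r}$, the entries of $\kappa$ recorded in $\mathcal{P}$ are also entries of $\kappa'$. Thus $|\mathcal{P}|\leq k\sum_{r=0}^kn(a_r)$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

By Mostow--Prasad rigidity, we can list the isometry classes of hyperbolic 3-manifolds as $M_1,M_2,\dots$. Let $\mathcal{U}_r$ consist of $M_r$ and, if it has cusps, its fillings with $\min_j|\kappa_j|\geq L(M_r)$. By Theorem \ref{main1}, the number of members of $\mathcal{U}_r$ with any one volume is bounded in terms of $r$.

It remains to show that finitely many $\mathcal{U}_r$ contain all manifolds of volume at most $V_0$. If not, choose for each $n$ a manifold of volume at most $V_0$ outside $\mathcal{U}_1\cup\dots\cup\mathcal{U}_n$. Each $\mathcal{U}_r$ then contains only finitely many terms of this sequence. In particular, there is a subsequence of pairwise non-isometric manifolds. By Theorem \ref{JT}, infinitely many of them lie in a single $\mathcal{U}_r$, a contradiction.\qed

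\section{Proof of Theorem \ref{main3}}\label{pf3}

The bound \eqref{642} follows from Lemma \ref{group}. To count sporadic volumes, we first discard the finitely many volumes of fillings that are not long.

\begin{clm}\label{window}
There is $n\geq2$ such that, for every $H\geq n$, fewer than $n$ sporadic volumes $V$ satisfy $H^{-8}\leq\vol M-V\leq H^{-4}$.
\end{clm}

\begin{proof}
Suppose that every $n$ fails, say at $H_n\geq n$. For each of $n$ sporadic volumes in the corresponding interval, choose two filling coefficients of that volume in different $G_M$-orbits. Regard the resulting pairs $\kappa^{n,s}=(\kappa_1^{n,s},\kappa_2^{n,s})$ as coefficients for the potential $\Phi(u_1)+\Phi(u_2)$. By Lemma \ref{unfill}, \eqref{data} holds for large $n$ with $a=5$ and $b_n=0$. Coprime pairs giving different volumes are not proportional. So Proposition \ref{makearc} gives an index $s_0$ and an algebraic arc with moving slopes, along which $\Theta(u_1)-\Theta(u_2)$ is constant. Let
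\[\sigma=\begin{pmatrix}\alpha&\beta\\\alpha'&\beta'\end{pmatrix},\qquad\epsilon=\det\sigma\]
be given by Proposition \ref{transc2}.

We first show that $\sigma\in G_M$. If $\epsilon=1$, put $u^*:=u_1$ and $v^*(\zeta):=v(\zeta)$. If $\epsilon=-1$, put $u^*:=\overline{u}_1$ and $v^*(\zeta):=\overline{v(\overline\zeta)}$. In both cases $w^*:=(u^*,v^*(u^*))$ equals $x_1+i\epsilon y_1$, so $\dot w_2=\sigma\dot w^*$ along the arc. Define
\[U(\zeta):=\alpha\zeta+\beta v^*(\zeta),\qquad F_0(\zeta):=\alpha'\zeta+\beta'v^*(\zeta),\qquad F_{r+1}:=F_r'/U'.\]
By (P2), the derivative of $v^*$ is nowhere real on $B$. Hence $U'$ has no zero there, and all the $F_r$ are holomorphic near $B$. Near the origin, $\sigma$ maps the graph of $v^*$ to the graph of a function $\tilde v$, and $\tilde v^{(r)}\circ U=F_r$.

Along the arc we have $\dot u_2=U'(u^*)\dot u^*\neq0$ and $v'(u_2)\dot u_2=F_0'(u^*)\dot u^*$. Dividing, and then differentiating repeatedly, gives
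\[v^{(r)}(u_2)=F_r(u^*)\qquad(r\geq1).\]
Let $u_{2,n}$ and $u_n^*$ be the values of $u_2$ and $u^*$ at $u(\kappa^{n,s_0})$. By Proposition \ref{makearc}(1), the sequence
\begin{equation}\label{negl}
v^{(r)}(u_{2,n})-F_r(u_n^*)
\end{equation}
is negligible for each $r\geq1$. Since $u_{2,n}$ and $u_n^*$ tend to $0$, it follows that $v^{(r)}(0)=\tilde v^{(r)}(0)$ for all $r\geq1$. Both functions vanish at $0$, so $\tilde v=v$. That is, $\sigma\in G_M$.

By Lemma \ref{group}, there is $r\geq1$ with $v^{(r+1)}(0)\neq0$. For this $r$, the function $v^{(r)}$ is bi-Lipschitz near $0$, and \eqref{negl} equals $v^{(r)}(u_{2,n})-v^{(r)}(U(u_n^*))$ for large $n$. So $u_{2,n}-U(u_n^*)$ is negligible, and hence so is $v(u_{2,n})-F_0(u_n^*)$. This says that $w_2[s_0]=\sigma w^*[s_0]$, or
\[x_2[s_0]=\sigma x_1[s_0],\qquad y_2[s_0]=\epsilon\sigma y_1[s_0].\]
As $\epsilon\det\sigma=1$, we get $\ell_2[s_0]=\ell_1[s_0]$, which is nonzero by \eqref{values}. By \eqref{fill}, the sequence $\mu_2^{n,s_0}-\sigma\mu_1^{n,s_0}$ is negligible. Its entries are rational with bounded denominators, so it vanishes for almost all $n$. For those $n$,
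\[\kappa_2^{n,s_0}=\epsilon(\sigma^T)^{-1}\kappa_1^{n,s_0}.\]
Since $\epsilon\sigma\in G_M$, this contradicts the choice of the pairs.
\end{proof}

By Lemma \ref{unfill}, only finitely many fillings have $\vol M-V>n^{-4}$, and a long filling with $|p|+|q|\leq T$ has $\vol M-V\geq C^{-1}T^{-2}$. The range between these two bounds is covered by $O(\log\log T)$ of the intervals in Claim \ref{window}, taken with $H=n,n^2,n^4,\dots$. This proves Theorem \ref{main3}.\qed

\end{document}
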